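# Pseudo-Anosov dynamics on character varieties and the Katzarkov–Pantev–Simpson conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a subgroup of the mapping class group of a closed surface has Zariski dense orbits on the character variety of a semisimple group if and only if it contains a pseudo-Anosov element. If it also contains a multitwist, its action on the compact character variety is weakly mixing. This proves the density conjecture of Katzarkov, Pantev and Simpson for semisimple groups and every non-isotrivial family of curves. It also extends Banerjee's theorems on $|kD|$, $k\ge7$, to all very ample linear systems of genus at least two except scrolls, where they are false.

## 1. Introduction

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, and let $\pi=\pi_1\Sigma$. For a connected complex reductive group $G$, put $\mathcal X_G=\operatorname{Hom}(\pi,G)/\!/G$. For a compact connected group $K$, put $\mathcal X_K=\operatorname{Hom}(\pi,K)/K$, with its symplectic measure. The mapping class group $\operatorname{Mod}(\Sigma)$ preserves each component of these spaces, so density and ergodicity are always meant on a component.

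### Previous results

Goldman [Go2] and Pickrell–Xia [PX] proved that the full mapping class group is ergodic on the components of $\mathcal X_K$.

Katzarkov, Pantev and Simpson [KPS] found Zariski dense orbits for $GL_n$, $n$ odd, in two cases: hyperelliptic monodromy in large genus, and Lefschetz pencils of large degree on surfaces with $b_1=0$. They conjectured density for (i) every non-isotrivial family of curves and (ii) every sufficiently ample Lefschetz pencil; see [Ba, Conjecture 1.3].

The best result so far is due to Banerjee [Ba]. For a very ample divisor $D$ on a smooth projective surface and $k\ge7$, he proves that the monodromy of $|kD|$ has Zariski dense orbits on $\mathcal X_G$ and is ergodic on $\mathcal X_K$, for $G$ and $K$ semisimple. He also shows that the abelianization of $G$ can obstruct density. He leaves (i) open and asks which subgroups of $\operatorname{Mod}(\Sigma)$ have dense orbits.

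### New results

**Theorem A.** *Let $G$ be connected reductive, let $\mathcal X$ be a component of $\mathcal X_G$, and let $\Gamma\le\operatorname{Mod}(\Sigma)$.*

1. *If $\Gamma$ contains a pseudo-Anosov element, then $\mathbb C(\mathcal X)^\Gamma=\mathbb C(\mathcal X_A)^\Gamma$, where $A=G/[G,G]$.*
2. *Suppose $G\neq1$ is semisimple. Then $\Gamma$ has a Zariski dense orbit on $\mathcal X$ if and only if it contains a pseudo-Anosov element. In that case very general orbits are dense, and $\Gamma$ preserves no hypersurface.*

A *multicurve* is a nonempty family of disjoint, essential, pairwise non-isotopic simple closed curves. A *multitwist* is a product of nonzero powers of the Dehn twists about its components.

**Theorem B.** *Let $K$ be compact, connected and semisimple. If $\Gamma\le \operatorname{Mod}(\Sigma)$ contains a pseudo-Anosov element and a multitwist, then $\Gamma$ is weakly mixing, hence ergodic, on each component of $\mathcal X_K$.*

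**Corollary C.** *Let $\Gamma$ have finite index in the monodromy group of a non-isotrivial smooth projective family of curves of genus $g\ge2$ over a smooth connected quasi-projective base.*

1. *For semisimple $G$, the group $\Gamma$ has Zariski dense orbits on every component of $\mathcal X_G$.*
2. *For reductive $G$ that is not semisimple, this holds if and only if no nonzero class in $H_1(\Sigma,\mathbb Z)$ has finite $\Gamma$-orbit.*
3. *If the image of the base in $M_g$ is not relatively compact, then the conclusion of Theorem B holds.*

A polarized surface $(X,L)$ is a *scroll* if $X$ is a $\mathbb P^1$-bundle over a curve and $L$ has degree one on the fibres.

**Corollary D.** *Let $L$ be very ample on a smooth projective surface $X$, with sectional genus at least two. Let $G$ and $K$ be nontrivial and semisimple. The following are equivalent:*

- *$(X,L)$ is not a scroll;*
- *the monodromy of $|L|$ has Zariski dense orbits on each component of $\mathcal X_G$;*
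- *the monodromy of $|L|$ is weakly mixing on each component of $\mathcal X_K$.*

*In particular all three hold if $L=kD$ with $k\ge2$.*

**Scope.** We do not prove ergodicity for families without degenerations. We also do not address the refinement in [KPS] about tangent spaces at representations with finite image.

For $g=2$ and $G=SL_2$, Theorem A disagrees with Theorem 1.2 of the preprint [Sa2], which asserts that a certain group containing pseudo-Anosov elements has an invariant rational function. I have not located the source of the disagreement. That case needs a separate explicit count, marked in Lemma 5.2, which is used only when $g=2$ and $G$ has a simple factor of rank one. The examples of [Sa1] concern a non-orientable surface and the variety $\operatorname{Hom}(\pi,SU(2))$ in genus two, and are consistent with our results.

**Method.** Sections 3 and 4 show that a regular function whose orbit under a pseudo-Anosov spans a finite-dimensional space is constant. For $SL_2$ this follows from the multicurve basis [CM]. Our proof for all groups uses valuations, in the spirit of Morgan and Shalen, and the horospherical degeneration of Popov and Vinberg. Section 5 shows that the divisor class group is torsion, which takes us from regular functions to hypersurfaces and rational functions. Section 6 uses twist flows as in Goldman–Xia [GX].

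## 2. Preliminaries

Through Lemma 5.1, $G$ is simple and simply connected, of rank $r$. Fix a Borel subgroup $B=TU$, with Weyl group $W$, simple roots $\alpha_k$ and fundamental weights $\omega_k$. Let $V_k$ be the fundamental representations, with highest weight vectors $v_k^+$ and characters $\chi_k$. Define $k^*$ by $V_{k^*}\cong V_k^*$.

Let $h$ be the sum of the positive coroots, viewed as a cocharacter. Then $\langle\alpha_k,h\rangle=2$, the cocharacter $-h$ is conjugate to $h$, and
$$d_k:=\langle\omega_k,h\rangle=d_{k^*}>0 .$$

### 2.1. The varieties

Fix $z$ in the centre $Z(G)$ and put
$$R=\Big\{(x_i,y_i)\in G^{2g}:\prod_i[x_i,y_i]=z\Big\},\qquad \mathcal X=R/\!/\big(G\times Z(G)^{2g}\big).$$
The variety $R$ is étale over $\operatorname{Hom}(\pi,G/Z(G))$. By [HSS] it is therefore normal of pure dimension $(2g-1)\dim G$, and its general conjugation orbit is closed with finite stabilizer.

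Frobenius' formula gives
$$|R(\mathbb F_q)|=|G(\mathbb F_q)|^{2g-1}\sum_\vartheta \frac{\vartheta(z)}{\vartheta(1)^{2g-1}},\tag{1}$$
where $\vartheta$ runs over the irreducible characters of $G(\mathbb F_q)$. There are $O(q^r)$ of them [FG]. For large $q$ the nontrivial ones have degree at least a positive constant times $q^r$ [LS]. Since $|G(\mathbb F_q)|=q^{\dim G}(1+O(q^{-2}))$, we get
$$|R(\mathbb F_q)|=q^{\dim R}\big(1+O(q^{-2})+O(q^{-(2g-3)r})\big).\tag{2}$$
By Lang–Weil, $R$ is irreducible. As $z$ varies, $\mathcal X$ runs over the components of the character variety of the adjoint group. We call points of $R$ representations.

Given a cell decomposition of $\Sigma$, a *connection* assigns an element $c_e\in G$ to each oriented edge, inverted on reversing the edge. Its holonomy must be $z$ around one chosen face and $1$ around the others. Connections form an irreducible variety, isomorphic to $R$ times a power of $G$. Functions on $\mathcal X$ pull back to it.

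Let $a$ be a simple closed curve with $\rho(a)$ regular semisimple. The centralizer of $\rho(a)$ is a maximal torus. *Bending* $\rho$ along $a$ means cutting along $a$ and regluing by an element of this torus. The Dehn twist $T_a$ is the bending by $\rho(a)^{\pm1}$. We call $f\in\mathcal O(\mathcal X)$ **$a$-invariant** if, for general $\rho$, it is unchanged by all bendings along $a$.

### 2.2. Standard facts

**(F1)** Let $S$ be a compact oriented surface with a representation such that $H^0(S,\mathfrak g)=0$. Then $H^2(S,\partial S;\mathfrak g)=0$ by duality, so $H^1(S,\mathfrak g)\to H^1(\partial S,\mathfrak g)$ is onto. Equivalently, the boundary holonomies, conjugated by independent variables, define a submersion to a power of $G$.

**(F2)** The map $(\chi_1,\dots,\chi_r):G\to\mathbb C^r$ is flat. On the regular elements it is smooth, and its fibres there are single conjugacy classes. The non-regular elements have codimension $3$ [St1].

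**(F3)** For $l\geq 2$, the tuples in $G^l$ centralizing a nonzero element of $\mathfrak g$ have codimension at least $2r(l-1)$. For $n\ge3$, the $n$-tuples of Borel subalgebras with nonzero intersection have codimension at least $(n-2)r$.

To see (F3), note that the Lie algebra of a positive-dimensional algebraic subgroup contains a nonzero nilpotent or a nonzero cocharacter. These lie in countably many adjoint orbits $O$. Every nonzero orbit has dimension at least $2r$. The Borel subalgebras containing a given point of $O$ have codimension $\frac12\dim O$ [St2]. So the two loci associated with $O$ have codimension at least $(l-1)\dim O$ and $\frac12(n-2)\dim O$.

### 2.3. General position

**Lemma 2.1.** *Let $\mathbf a$ be a multicurve.*

1. *The conjugacy classes of its components define a dominant map from $R$ to a power of $G/\!/G$.*
2. *Let $\beta$ be an embedded arc meeting $\mathbf a$ exactly in its endpoints, whose lift to the universal cover joins distinct lifts of curves of $\mathbf a$. For general $\rho$, consider the centralizer tori at the two ends, compared along $\beta$. Every Borel subgroup containing the first is opposite to every Borel subgroup containing the second.*

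*Proof.* Let $\rho_0:\pi\to G$ be a Fuchsian representation into $SL_2(\mathbb R)$ composed with the principal homomorphism $\iota:SL_2\to G$. We claim that if $S\subset\Sigma$ is a pair of pants or a one-holed torus, then $\rho_0|_S$ lies in the closure of the restrictions to $S$ of points of $R$.

If $\Sigma\setminus S$ contains a one-holed torus, change $\rho_0$ there so as to multiply the commutator by $z$. This is possible because every element of $G$ is a commutator [Re]. Otherwise $g=2$, and both $S$ and its complement are pairs of pants. By (F1), a general representation of a pair of pants has a general triple of boundary classes. The triple remains general after one class is multiplied by $z^{\pm1}$. So a general representation of $S$ extends to a point of $R$. This proves the claim.

(1) Each component of $\Sigma\setminus\mathbf a$ contains an essential pair of pants, on which $\rho_0$ has $H^0=0$. By the claim, $H^0(\Sigma\setminus\mathbf a,\mathfrak g)=0$ for general $\rho$. Dually $H^2(\Sigma,\mathbf a;\mathfrak g)=0$. Hence $H^1(\Sigma,\mathfrak g)\to H^1(\mathbf a,\mathfrak g)$ is onto, which gives dominance.

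(2) The condition, together with regular semisimplicity, is open. It depends only on a regular neighbourhood of $\beta$ and the curves it meets, which is a pair of pants or a one-holed torus. So it suffices to check it for $\rho_0$.

The two hyperbolic axes are disjoint and have distinct endpoints. We may take them to be $(0,\infty)$ and $(s,s')$ with $0<s<s'$. The tori are then $T$ and $\iota(p)T\iota(p)^{-1}$, where $p\in SL_2(\mathbb R)$ has positive entries. By the Gauss decomposition of $p$ and [Lu, Proposition 5.9], the element $\iota(p)$ is totally positive. All its generalized minors are therefore nonzero [FZ]. Thus $u\,\iota(p)\,u'\in B^-B$ for all $u,u'\in W$, as required. ∎

### 2.4. Valued fields

Let $\mathbb K\supset\mathbb C$ have a nontrivial non-archimedean absolute value that is trivial on $\mathbb C$, with valuation ring $\mathbb K^\circ$. The Cartan decomposition $G(\mathbb K)=G(\mathbb K^\circ)T(\mathbb K)G(\mathbb K^\circ)$ assigns to $x\in G(\mathbb K)$ a dominant real coweight $\kappa(x)$. It is characterized by
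$$\langle\omega_k,\kappa(x)\rangle=\log\|x\|_k,$$
where $\|x\|_k$ is the largest absolute value of a matrix entry of $x$ on $V_k$.

The group $G(\mathbb K)$ acts isometrically on its Bruhat–Tits building, which is uniquely geodesic. The centre acts trivially, and the base point $o$ satisfies $d(o,xo)=|\kappa(x)|$ [BT].

When $\mathbb K$ is a Laurent series field we use three more standard properties:

- The stabilizer of $o$ is $G(\mathbb K^\circ)$.
- The orbit of $o$ meets the standard apartment in $T(\mathbb K)o$.
- If $t\in T(\mathbb K)$ translates this apartment by a regular vector $\mu$, then $t$ moves every point by at least $|\mu|$, with equality exactly on the apartment.

## 3. From a pseudo-Anosov to a curve

**Proposition 3.1.** *Let $\phi$ be pseudo-Anosov, and let $\mathcal F\subset\mathcal O(\mathcal X)$ be a finite-dimensional $\phi$-stable subspace. There is an essential simple closed curve $a$ such that every $f\in\mathcal F$ is $a$-invariant.*

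*Proof.* Give $\Sigma$ the singular flat structure in which $\phi$ is affine and preserves the horizontal and vertical directions. Replacing $\phi$ by a nonzero power, assume that it fixes the singularities and contracts the horizontal direction.

Triangulate $\Sigma$ by saddle connections. None is vertical, so each edge has a positive width $w_e^0=\int_e|dx|$. In each triangle, one width is the sum of the other two. Let $\Lambda$ be the cone of positive solutions $(w_e)$ of these linear equations.

Call $w\in\Lambda$ *bad* if there is a connection $c$ over some valued field $\mathbb K$ such that
$$\kappa(c_e)=w_eh\ \text{ for all } e,\qquad |f(c)|>1\ \text{ for some } f\in\mathcal F.$$
Otherwise call $w$ *good*. Both notions are invariant under positive scaling.

**Step 1: $w^0$ is good.** Suppose $\kappa(c_e)=w_e^0h$ for all $e$. The connection gives an equivariant map $\Psi$ from the vertices of the universal cover $\widetilde\Sigma$ to the building. The ends of a lift of $e$ go to points at distance $w_e^0|h|$.

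In each triangle, one of the three distances is the sum of the other two. So the three image points lie on one geodesic segment, in the order of the $x$-coordinates of the vertices. Extend $\Psi$ over the triangle by projecting to the $x$-coordinate and parametrizing this segment at speed $|h|$. Geodesics are unique, so the extensions agree on shared edges. Hence every piecewise linear loop $\gamma$ at a base singularity satisfies
$$d(o,c(\gamma)o)\le|h|\int_\gamma|dx|.$$

For generators $\gamma_i$ of $\pi$, it follows that $\kappa(c(\phi^n\gamma_i))\to0$. Each $f\in\mathcal F$ can be written as $f(\rho)=f_n(\rho\circ\phi_*^n)$ with $f_n\in\mathcal F$. Thus $f(c)$ is a polynomial in the entries of $\operatorname{Ad}c(\phi^n\gamma_i)$, with complex coefficients and degree bounded independently of $n$. Letting $n\to\infty$ gives $|f(c)|\le1$.

**Step 2: there are good rational points near $w^0$.** We use the theorem of Bieri–Groves [BG]. For units $u_1,\dots,u_m$ on a complex affine variety, the vectors $(\log|u_i|)_i$ at its points over valued fields form a finite union of rational polyhedral cones.

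Apply this to the matrix entries of the $c_e$ and a basis of $\mathcal F$, on each stratum where a prescribed subset of these functions vanishes. It follows that the good set is defined by a finite Boolean combination of linear equations and inequalities over $\mathbb Q$. Rational points are dense in any such set. So we may choose a good rational $w$ close to $w^0$.

**Step 3: bending.** Replace the widths of the triangles by $w$, keeping their heights. This gives a flat structure with the same cone angles. Rescale so that $w$ is integral. The vertical foliation then decomposes into maximal cylinders of integral widths $m_j$. Their core curves $a_j$ form a multicurve, and
$$w_e=\sum_jm_j\,\#(e\cap a_j).$$
The universal cover is CAT(0), so consecutive crossings along an edge lie on distinct lifts. Take a general $\rho$, so that Lemma 2.1(2) holds for all arcs between consecutive crossings.

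Let $\mathbf T$ be the product of the centralizer tori of the $\rho(a_j)$. In the $j$-th torus choose any cocharacter $h_j$ conjugate to $h$. Bend by $(h_j(t)^{m_j})_j$ over $\mathbb C((t^{-1}))$, with $\log|t|=1$. The holonomy of an edge becomes
$$\lambda_1(t)^{m_{j_1}}\cdots\lambda_l(t)^{m_{j_l}}c_e,$$
with one cocharacter $\lambda_i$, conjugate to $h$, for each crossing.

On $V_k$ we have $\lambda_i(t)=t^{d_k}\Pi_i+\text{lower terms}$, with $\Pi_i$ of rank one. Lemma 2.1(2) gives $\Pi_i\Pi_{i+1}\ne0$, so $\Pi_1\cdots\Pi_l\neq0$. The bent connection therefore has $\kappa=w_eh$ on each edge $e$. Since $w$ is good, every $f\in\mathcal F$ stays bounded as $t\to\infty$.

The same argument applies after first bending $\rho$ by a general element of $\mathbf T$. So every exponent $(\mu_j)$ of the Laurent polynomial $f|_{\mathbf T}$ satisfies
$$\sum_jm_j\langle\mu_j,h_j\rangle\le0$$
for all choices of the $h_j$. If $\mu_j\ne0$, some choice of $h_j$ makes $\langle\mu_j,h_j\rangle>0$. Hence all $\mu_j$ vanish, and we may take $a=a_1$. ∎

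## 4. Two filling curves

**Proposition 4.1.** *Suppose the simple closed curves $a$ and $b$ fill $\Sigma$. If $f\in\mathcal O(\mathcal X)$ is both $a$-invariant and $b$-invariant, then $f$ is constant.*

Put $a$ and $b$ in minimal position, with $N$ intersection points, and take the cell decomposition dual to $a\cup b$. It has $N$ squares, arranged in one annulus along $a$. Call the edges crossing $b$ *horizontal* and those crossing $a$ *vertical*.

Write $x_j,x_j'$ for the holonomies along the bottom and top of the $j$-th square, and $c_j$ for the vertical holonomies. After absorbing $z^{\pm1}$ into $x_1$, the equations for a connection are
$$x_jc_j=c_{j-1}x_j'\qquad(j\in\mathbb Z/N).\tag{3}$$
Put $x=x_1\cdots x_N$ and $x'=x_1'\cdots x_N'$. Given the horizontal holonomies, solutions of (3) correspond to elements $c_0$ with $xc_0=c_0x'$. Changing $c_0$ is bending along $a$.

The horizontal edges form a ribbon graph onto which $\Sigma\setminus a$ retracts. It has no vertex of valence one, because there are no bigons. Erase its vertices of valence two. The resulting graph has an edge set $E$, where $e\in E$ consists of $w_e$ original edges. Its valences satisfy
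$$n_v\ge3,\qquad\sum_v(n_v-2)=4g-4.\tag{4}$$
Orient the edges of $E$. Up to gauge transformations at the erased vertices, the horizontal holonomies are a point $y\in G^E$.

### 4.1. Integrality

Let $Y'\subset G^E$ be defined by the $r$ equations $\chi_k(x)=\chi_k(x')$. Let $Y^\circ\subset Y'$ be the open set where $x$ and $x'$ are regular, and let $Y$ be its closure.

By (F2) and Lemma 2.1(1), a nonempty open subset of the variety of connections maps smoothly onto $Y^\circ$. So $Y$ is irreducible, of codimension at most $r$. Since $f$ is constant on general fibres, it descends to a regular function on $Y^\circ$.

We claim that $Y'\setminus Y^\circ$ has codimension at least $r+2$ in $G^E$. Where $H^0(\Sigma\setminus a,\mathfrak g)=0$, it has codimension at least $r+3$, by (F1) and (F2).

Now suppose $H^0\neq0$ on a component of $\Sigma\setminus a$, whose fundamental group is free of rank $l\ge2$. By (F3), this has codimension at least $2r(l-1)$. That is at least $r+2$ unless $r=1$ and $l=2$. In that case $a$ separates. The boundary trace on the other component is nonconstant, so the equation $\chi_1(x)=\chi_1(x')$ adds one to the codimension. This proves the claim.

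Thus $f$ is regular on the normalization of $Y$, so it is integral over $\mathcal O(Y)$. Exchanging $a$ and $b$ shows that $f$ is integral over the ring generated by the entries of the vertical holonomies. In particular, over any valued field,
$$c_j\in G(\mathbb K^\circ)\ \text{ for all } j\quad\Longrightarrow\quad|f|\le1.\tag{5}$$

### 4.2. A compactification

Embed $G^E$ as a closed subvariety of
$$\mathbb M=\prod_{e\in E}\prod_k\operatorname{End}(V_k).$$
Let $\mathbb C^*$ act on the block $(e,k)$ with weight $w_ed_k$. Let $\widehat Y\subset\mathbb C\times\mathbb M$ be the closure of $\{(s,s\cdot y):s\ne0,\ y\in Y\}$. Then $\overline Y=(\widehat Y\setminus0)/\mathbb C^*$ is a projective compactification of $Y$.

To describe its boundary, put
$$\mathcal A=\{(t_1pv_1^+,\dots,t_rpv_r^+):p\in G,\ t_k\in\mathbb C\}\subset\prod_kV_k .$$
This is a closed irreducible variety of dimension $\dim G/B+r$. Let $H$ be the set of half-edges, and write points of $\mathcal A^H$ as $(v_{\eta,k})$. Define $m:\mathcal A^H\to\mathbb M$ by assigning to an edge $e$ with half-edges $\eta,\bar\eta$ the matrices $v_{\eta,k}\otimes v_{\bar\eta,k^*}$.

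We have $\dim\mathcal A^H=|E|(\dim G+r)$. Rescaling the two factors of each tensor shows that general fibres of $m$, hence all nonempty fibres, have dimension at least $r|E|$.

**The boundary $\widehat Y\cap\{s=0\}$ lies in the image of $m$.** Indeed, a boundary point $(0,(M_{e,k}))$ is the limit of a Laurent series point $(s,s\cdot y)$. Put $\nu=-\log|s|>0$. Then
$$\nu w_eh-\kappa(y_e)=\sum_l\epsilon_l\alpha_l^\vee,\qquad\epsilon_l\ge0,$$
and $M_{e,k}\neq0$ exactly when $\epsilon_k=0$.

If $\epsilon_k=0$, then $\langle\alpha_k,\kappa(y_e)\rangle\ge2\nu w_e>0$. Every weight of $V_k$ other than $\omega_k$ is at most $\omega_k-\alpha_k$, so only the highest weight survives in the limit. Write $y_e=ptp'$ in the Cartan decomposition, and let $\bar p,\bar p'\in G(\mathbb C)$ be the reductions. For every $k$, the matrix $M_{e,k}$ is a multiple of $\bar p\,\Pi_k\bar p'$, where $\Pi_k$ projects to the highest weight line. This has the required form.

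The traces $\chi_k(x)$ and $\chi_k(x')$ extend to polynomials on $\mathbb M$, homogeneous of weight $Nd_k$. For an edge traversed backwards, we use the transpose of its $k^*$-block. Let $P_k$ and $P_k'$ be the pullbacks of these polynomials under $m$.

A *corner* is a pair $(\eta,\eta')$ of cyclically consecutive half-edges at a vertex. It has $r$ *pairings* $\langle v_{\eta,k^*},v_{\eta',k}\rangle$. The two boundary cycles of the ribbon graph together pass through each corner exactly once. Up to nonzero constants, the $2r$ functions $P_k,P_k'$ are therefore **nonconstant monomials in pairwise disjoint sets of pairings**. For each $k$, every corner contributes one factor to $P_kP_k'$.

### 4.3. A dimension estimate

**Lemma 4.2.** *Let $Q\subset\mathcal A^H$ be closed and irreducible. Suppose that $P_k=P_k'$ on $Q$ for all $k$, and that some $P_k$ vanishes on $Q$. Then $\operatorname{codim}Q\ge r+1$.*

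*Proof.* Let $J$ be the set of $(\eta,k)$ such that $v_{\eta,k}=0$ on $Q$. The stratum where exactly these vectors vanish is one $G^H$-orbit. It has codimension at least $2|J|$, since each vanishing vector removes one scale parameter and at least one flag parameter.

Parametrize the stratum by $v_{\eta,k}=p_\eta v_k^+$ for $(\eta,k)\notin J$. Let $Q'\subset G^H$ be an irreducible component of the preimage of $Q$. Then
$$\operatorname{codim}Q\ge2|J|+\operatorname{codim}Q'.$$

Define $\Delta:G\to\mathbb C^r$ by $\Delta_k(p)=\langle v_{k^*}^+,pv_k^+\rangle$. It is invariant under $U$ on both sides. Let $w_0$ be the longest element of $W$. The Bruhat cell $Bw_0uB$ has codimension $\ell(u)$. On it, $\Delta_k$ vanishes exactly when $u\omega_k\ne\omega_k$, which happens for at most $\ell(u)$ indices. The torus rescales the other coordinates independently. So all fibres of $\Delta$ have codimension $r$, and $\Delta$ is flat.

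Let $\delta$ be the map on $G^H$ that records $\Delta(p_\eta^{-1}p_{\eta'})$ at all corners. Let $\Omega\subset G^H$ be the open set where, at each vertex, the subalgebras $\operatorname{Ad}(p_\eta)\mathfrak b$ have zero intersection.

We claim that $\delta$ is flat on $\Omega$. It suffices to consider one vertex, with elements $p_1,\dots,p_n$ in cyclic order. Consider
$$G^n\times U^n\to G^n,\qquad(p_i,u_i)_i\mapsto(q_i)_i=(u_ip_i^{-1}p_{i+1})_i .$$
At $u_i=1$, varying the $p_i$ gives the tangent space to $\{q_1\cdots q_n=1\}$. Moreover,
$$q_1\cdots q_n=p_1^{-1}\Big(\prod_ip_iu_ip_i^{-1}\Big)p_1.$$
So the map is a submersion there if $\sum_i\operatorname{Ad}(p_i)\mathfrak u=\mathfrak g$. By the Killing form, this is equivalent to $\bigcap_i\operatorname{Ad}(p_i)\mathfrak b=0$. Composing with $\Delta^n$ proves the claim.

*Case 1: $Q'$ meets $\Omega$.* If $J=\varnothing$, then $\delta(Q')$ satisfies $r-1$ binomial equations and two monomial equations, in disjoint sets of variables. So $\operatorname{codim}Q'\ge r+1$.

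Suppose $J\neq\varnothing$. Each vector occurs in two pairings, so at most $2|J|$ of the monomials vanish on the whole stratum. Hence at least $r-|J|$ of the equations $P_k=P_k'$ remain nontrivial, and they involve disjoint variables. Thus $\operatorname{codim}Q\ge r+|J|\ge r+1$.

*Case 2: $Q'$ misses $\Omega$.* Then the condition defining $\Omega$ fails on all of $Q'$ at some vertex $v$. Suppose $\operatorname{codim}Q\le r$. By (F3), we must have $J=\varnothing$ and $n_v=3$. Moreover, $Q'$ is the product of a subvariety $Q_v\subset G^3$ of codimension $r$ with all the other factors.

By (4) there are other vertices. By the flatness just proved, their pairings are algebraically independent over $\mathbb C(Q_v)$. For each $k$, the functions $P_k$ and $P_k'$ are multiples of distinct monomials in those pairings. So $P_k=P_k'$ forces both coefficients to vanish on $Q_v$.

Thus at least $2r$ of the $3r$ pairings at $v$ vanish on $Q_v$. Some two of the three corners account for at least $4r/3>r$ of them. The map $G^3\to G^2$ recording $p_\eta^{-1}p_{\eta'}$ at these two corners is a trivial fibration, and $\Delta$ is flat. Hence $\operatorname{codim}Q_v>r$, a contradiction. ∎

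### 4.4. Proof of Proposition 4.1

Suppose $f$ is nonconstant. It has a polar prime divisor on the normalization of $\overline Y$. By §4.1, this divisor lies over the boundary. The affine cone $C\subset\mathbb M$ over its image has dimension $\dim Y\ge|E|\dim G-r$.

By §4.2, some component of $m^{-1}(C)$ dominates $C$ and has codimension at most $r$. The equations $P_k=P_k'$ hold on it. By Lemma 4.2, no $P_k$ vanishes identically on it. So at a general point of $C$ all the extended traces are nonzero, and hence so are all the blocks $M_{e,k}$.

Take a curve germ through a general point of the polar divisor, with generic point in $Y^\circ$. After a ramified base change it lifts to $\widehat Y\setminus 0$. We obtain a Laurent series field $\mathbb K$, a point $y\in Y^\circ(\mathbb K)$ and $s\in\mathbb K$, with $\nu=-\log|s|>0$, such that
$$|f(y)|>1,\qquad\kappa(y_e)=\nu w_eh,\qquad\log|\chi_k(x)|=\nu Nd_k .$$
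Using the Cartan decomposition, factor each $y_e$ into $w_e$ elements with $\kappa=\nu h$. This gives horizontal holonomies with $\kappa(x_j)=\kappa(x_j')=\nu h$.

After a finite extension of $\mathbb K$, the semisimple part of $x$ is conjugate to some $t\in T(\mathbb K)$ with $\mu=\log|t|$ dominant. Then
$$\nu Nd_k=\log|\chi_k(x)|\le\langle\omega_k,\mu\rangle\le\log\|x\|_k\le\nu Nd_k .$$
So $\mu=\nu Nh$, which is regular. Hence $x$ and $x'$ are regular semisimple. Enlarging $\mathbb K$ again if necessary, we have $pxp^{-1}=p'x'p'^{-1}=t$ for some $p,p'\in G(\mathbb K)$.

The points $px_1\cdots x_j\,o$, for $0\le j\le N$, form a path of length $|\mu|$ from $po$ to $tpo$. By §2.4, the point $po$ lies in the standard apartment, and the path is a geodesic divided into $N$ equal parts. Multiplying $p$ on the left by an element of $T(\mathbb K)$, we may assume $po=o$. Do the same for $p'$.

The two paths now coincide. Therefore
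$$c_j=(px_1\cdots x_j)^{-1}(p'x_1'\cdots x_j')\in G(\mathbb K^\circ).$$
These elements satisfy $c_N=c_0$ and (3). By (5), $|f(y)|\le1$, a contradiction. ∎

**Theorem 4.3.** *If $\phi$ is pseudo-Anosov, every finite-dimensional $\phi$-stable subspace of $\mathcal O(\mathcal X)$ consists of constants.*

*Proof.* By Proposition 3.1, its elements are $a$-invariant for some $a$. By stability they are $\phi^n(a)$-invariant for every $n$. For large $n$, the curves $a$ and $\phi^n(a)$ fill $\Sigma$. Apply Proposition 4.1. ∎

## 5. Divisors and the proof of Theorem A

**Lemma 5.1.** *Every unit of $\mathcal O(R)$ is constant.*

*Proof.* The variety $G$ has only constant units, so a unit $u$ on $R$ is conjugation invariant. Let $\theta$ be the automorphism $y_1\mapsto y_1x_1$ of $R$, which lifts a Dehn twist. If $x_1\in T$, then
$$t\mapsto u(x_1,y_1t,\dots)/u(x_1,y_1,\dots)$$
is a unit on $T$ with value $1$ at the identity, hence a character. This character is constant along each irreducible component of $\{x_1\in T\}$. Choose a component whose conjugates are dense in $R$, and let $\lambda$ be its character.

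The unit $u'=\theta^*u/u$ equals $\lambda(x_1)$ on this component. Thus
$$\prod_{w\in W}\big(u'-(w\lambda)(x_1)\big)=0$$
on all of $R$, the coefficients being read as class functions of $x_1$.

Choose $[x_2,y_2]=z$ and restrict to the copy $\{(x_1,1,x_2,y_2,1,\dots,1)\}$ of $G$. There $u'$ is constant, which forces $\lambda=0$. Hence $\theta^*u=u$.

The same argument applies to every nonseparating curve, since $R$ is the variety of representations of $\Sigma$ minus a disc with boundary holonomy $z$. It also applies to every $Z(G)^{2g}$-translate of $u$. The symmetric functions of these translates are therefore $\operatorname{Mod}(\Sigma)$-invariant functions on $\mathcal X$. They are constant by Theorem 4.3, so $u$ is constant. ∎

Now take finitely many triples $(G_i,R_i,\mathcal X_i)$ as in §2.1. Put $\widetilde G=\prod G_i$, $R=\prod R_i$ and $\mathcal Y=\prod\mathcal X_i$.

**Lemma 5.2.** *The divisor class group of $\mathcal Y$ is torsion.*

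*Proof.* We first choose smooth invariant open sets $R_i^\circ\subset R_i$ with
$$|R_i^\circ(\mathbb F_q)|=q^{\dim R_i}\big(1+O(q^{-3/2})\big).\tag{6}$$
By (2) and normality, the smooth locus works unless $g=2$ and $G_i=SL_2$.

*The case $g=2$, $G_i=SL_2$.* For odd $q$, the group $SL_2(\mathbb F_q)$ has $q-2$ irreducible characters of degree $q\pm1$. Half of them, up to $O(1)$, are trivial on the centre. It has five other nontrivial characters, all of degree at least $(q-1)/2$. By (1),
$$|R_i(\mathbb F_q)|=\begin{cases}q^9+O(q^7),&z=-1,\\ q^9+q^8+O(q^7),&z=1.\end{cases}$$
For $z=-1$ the smooth locus again works.

For $z=1$ we also remove the reducible representations. These are described by a line in $\mathbb C^2$, a character $\lambda\in(\mathbb C^*)^4$ and a cocycle in $Z^1(\pi,\lambda^2)$. The cocycle space has dimension $3$, except that it has dimension $4$ when $\lambda^2=1$. A general reducible representation has a unique invariant line. So the reducible locus has exactly one component of dimension $8$, and has $q^8+O(q^{15/2})$ points. This gives (6). Its image in $\mathcal X_i$ has dimension $4$, hence codimension $2$.

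*The general argument.* Put $R^\circ=\prod R_i^\circ$ and $n=\dim R^\circ$. Every prime divisor of $\mathcal Y$, or of $R/\!/\widetilde G$, is dominated by a prime divisor of $R^\circ$. Indeed, it is dominated by a prime divisor of $R$, and the divisors we removed have images of codimension two.

A unit on $R^\circ$ is conjugation invariant, so it is a rational function on $R/\!/\widetilde G$. By the preceding paragraph it has no zeros or poles there. It is therefore a unit on $R$, and is constant by Lemma 5.1.

Choose a smooth projective compactification $\overline R$ of $R^\circ$ whose boundary is a divisor, with $s$ components. Spread out and reduce to a finite field, with good reduction. By (6) and Lang–Weil,
$$|\overline R(\mathbb F_q)|=q^n+sq^{n-1}+O(q^{n-3/2})$$
over all finite extensions of that field. Deligne's purity theorem [De] and Poincaré duality give $b_1(\overline R)=0$ and $b_2(\overline R)=s$.

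So $\operatorname{Pic}\overline R$ is finitely generated, of rank at most $s$. The boundary components are independent in it, because $R^\circ$ has only constant units. Hence $\operatorname{Pic}R^\circ$ is finite.

Let $D$ be a prime divisor of $\mathcal Y$. A positive multiple of the sum of the prime divisors of $R^\circ$ dominating $D$ is the divisor of a function $f$. Since units are constant, $f$ transforms by a character of $\widetilde G\times Z(\widetilde G)^{2g}$. A power of $f$ thus descends to $\mathcal Y$. Its order along a prime divisor of $\mathcal Y$ is detected on a dominating divisor of $R^\circ$. So its divisor is a positive multiple of $D$. ∎

### Proof of Theorem A

Let $G$ be connected reductive, with connected centre $Z^0$, and let $\widetilde G$ be the universal cover of $[G,G]$. A component $\mathcal X$ is a finite quotient of $(R/\!/\widetilde G)\times(Z^0)^{2g}$, for a suitable $R=\prod R_i$. There is a finite surjective equivariant map
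$$\mathcal X\to\mathcal Y\times\mathcal X_A .$$
The fibres of $\mathcal X\to\mathcal X_A$ are irreducible. Indeed, after lifting a point of $\mathcal X_A$ to $(Z^0)^{2g}$, its fibre is an image of $R$.

Let $\phi\in\Gamma$ be pseudo-Anosov. **We claim that no $\phi$-invariant hypersurface of $\mathcal X$ dominates $\mathcal X_A$.** It suffices to consider a prime divisor $D\subset\mathcal Y\times\mathcal X_A$ fixed by a nonzero power $\psi$ of $\phi$.

Since $\mathcal X_A$ is a torus, the product has the same class group as $\mathcal Y$. By Lemma 5.2, a positive multiple of $D$ is the divisor of a regular function $f$. Then $\psi^*f=uf$ for a unit $u$, which depends only on $\mathcal X_A$ by Lemma 5.1.

The restrictions of $f$ to the slices $\mathcal X_i\times\{\text{point}\}$ therefore span a finite-dimensional $\psi$-stable subspace of $\mathcal O(\mathcal X_i)$. They are constant by Theorem 4.3. So $f$ depends only on $\mathcal X_A$, proving the claim.

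If a $\Gamma$-invariant rational function were nonconstant on the general fibre of $\mathcal X\to\mathcal X_A$, the closure of a general level set would contradict the claim. The fibres are irreducible, so the function comes from $\mathcal X_A$. This proves (1).

For semisimple $G$, the claim says that there is no invariant hypersurface. By [KPS, Lemma 2.1 and Theorem 2.2], a finitely presented group acting on an irreducible affine variety with no nonconstant invariant rational function has dense very general orbits. We apply this to $\langle\phi\rangle$.

Conversely, a subgroup without pseudo-Anosov elements is finite or preserves a multicurve [Iv]. A finite-index subgroup then fixes an oriented essential curve $a$. By Lemma 2.1(1), some class function of $\rho(a)$ is nonconstant on $\mathcal X$. It takes finitely many values on each $\Gamma$-orbit, so no orbit is dense. ∎

## 6. Proof of Theorem B

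Let $G$ be the complexification of $K$. In a component of $\mathcal X_K$, let $M$ be the locus of representations whose centralizer is $Z(K)$. We use the following standard description.

The space $M$ is a real-analytic symplectic manifold of finite volume and full measure. It is connected, being a Zariski open subset of an irreducible moduli space of stable principal bundles [Ra]. It is a semialgebraic, maximal totally real submanifold of $\mathcal X^\circ$. Here $\mathcal X^\circ$ is the smooth symplectic open set of irreducible representations with centralizer $Z(G)$, in the corresponding component $\mathcal X$ of $\mathcal X_G$. In particular, a subvariety of complex codimension $j$ meets $M$ in real codimension at least $j$.

Choose finitely many generators $\psi_i$ of the real polynomial class functions on $K$. For an oriented simple closed curve $c$, let $\xi_{c,i}$ be the Hamiltonian vector field of $\psi_i(\rho(c))$. It is algebraic on $\mathcal X^\circ$ and tangent to $M$. By Goldman [Go1], its flow on $M$ is complete and is the bending by $\exp(t\nabla\psi_i(\rho(c)))$.

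Call $\rho(c)$ *strongly regular* if its centralizer is a maximal torus. In that case these flows give all bendings by that compact torus.

Let $F\in L^2(M)$ be $\Gamma$-invariant. Let $\theta=\prod_jT_{a_j}^{n_j}\in\Gamma$ be a multitwist, and put $a=a_1$.

**Step 1: $F$ is invariant under the flows of $\xi_{c,i}$ for $c\in\Gamma a$.** On the product of the bending tori of the $a_j$, the element $\theta$ acts as translation by $(\rho(a_j)^{\pm n_j})_j$. By Lemma 2.1(1), for almost every $\rho$ the holonomies are strongly regular and this element generates a dense subgroup.

The Birkhoff averages of a continuous function therefore converge almost everywhere to its average over the bending torus. By the mean ergodic theorem, these averages are dense in $L^2(M)^\theta$. They are invariant under the flows of $\xi_{a,i}$, hence so is $F$. Conjugating by $\Gamma$ gives the assertion.

**Step 2: the Lie algebra generated by these fields spans the tangent space at some point.** Choose $b\in\Gamma a$ filling with $a$. The mapping class $T_aT_b^{-1}$ is pseudo-Anosov [Th]. By Theorem A, we can choose $\rho\in M$ with Zariski dense $\langle T_a,T_b\rangle$-orbit. We can also require that all essential simple closed curves have strongly regular holonomy.

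Let $O$ be the orbit of $\rho$ under the flows of the $\xi_{a,i}$ and $\xi_{b,i}$. It contains $\langle T_a,T_b\rangle\rho$, so it is Zariski dense. By the orbit theorem for analytic vector fields [Su], $O$ is an immersed submanifold whose tangent space is spanned by the Lie algebra generated by these fields. Let $d=\dim O$.

Define $\Phi_l:\mathbb R^l\to O$ by applying $l$ of these flows to $\rho$, in a fixed cyclic order. Let $Z_l$ be the Zariski closure of its image. Since $\Phi_l$ is analytic, $Z_l$ is irreducible and is also the closure of the image of any neighbourhood of $0$.

For a small neighbourhood, that image lies in the set of points reached from $\rho$ by $l$ compact bendings along $a$ or $b$ at strongly regular holonomy. This set is semialgebraic and contained in $O$, so it has dimension at most $d$. Hence $\dim_{\mathbb C}Z_l\le d$.

The increasing sequence of irreducible varieties $Z_l$ stabilizes, and its union contains $O$. Therefore $d\ge\dim_{\mathbb C}\mathcal X=\dim_{\mathbb R}M$, as required.

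**Step 3: conclusion.** Let $\mathcal N\subset\mathcal X^\circ$ be the locus where the Lie algebra generated by the $\xi_{c,i}$, $c\in\Gamma a$, fails to span. It is Zariski closed and $\Gamma$-invariant, and it is proper by Step 2. By Theorem A, it has no component of codimension one.

So $\mathcal N\cap M$ has real codimension at least two, and $M\setminus\mathcal N$ is connected and of full measure. By Step 1, these fields and their brackets annihilate $F$ as a distribution. Thus $F$ is almost everywhere constant on $M\setminus\mathcal N$, and $\Gamma$ is ergodic.

Applying this to $K\times K$ shows that the diagonal action on $M\times M$ is ergodic. This is weak mixing. ∎

## 7. Families and pencils

**Proof of Corollary C.** Restrict the family to a smooth algebraic curve over which it is non-isotrivial. Its monodromy is infinite and preserves no multicurve [Sh], so it contains a pseudo-Anosov element [Iv]. Hence $\Gamma$ contains one too, and Theorem A gives (1).

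For (2), Theorem A and the criterion of [KPS] reduce the question to whether $\mathbb C(\mathcal X_A)^\Gamma=\mathbb C$. The torus $\mathcal X_A$ has character lattice $H_1(\Sigma,\mathbb Z)^{\dim A}$. Summing over a finite orbit of nontrivial characters gives a nonconstant invariant function.

Conversely, let $f_1/f_2$ be a nonconstant invariant function, with $f_1,f_2$ coprime Laurent polynomials. Each element of $\Gamma$ multiplies $f_1$ and $f_2$ by the same unit. The differences of the exponents occurring in $f_1$ or $f_2$ therefore form a finite invariant set containing a nonzero element. This proves (2).

In (3), the family degenerates to a singular stable curve along some curve germ. By stable reduction and the Picard–Lefschetz formula, a power of the local monodromy is a multitwist. So Theorem B applies. ∎

**Proof of Corollary D.** Take a Lefschetz pencil in $|L|$, and blow up its base points to obtain $\widehat X\to\mathbb P^1$. If some vanishing cycle is essential, the monodromy contains a Dehn twist of infinite order. The family is then non-isotrivial, so the monodromy also contains a pseudo-Anosov element. Theorems A and B apply.

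Otherwise each singular fibre consists of a smooth curve of genus $g$ and a $(-1)$-curve. Contracting these $(-1)$-curves gives a smooth family over $\mathbb P^1$. Since $g\ge2$, this family is a product $C\times\mathbb P^1$.

The resulting map $\widehat X\to C$ contracts all rational curves, so it descends to $X\to C$. Its general fibre is $\mathbb P^1$. It restricts to an isomorphism on a general member of the pencil, so its fibres have $L$-degree one. Since $L$ is ample, every fibre is reduced and irreducible. Hence $(X,L)$ is a scroll.

On a scroll, the projection identifies every smooth member of $|L|$ with the base curve. The monodromy is then trivial, and neither density nor ergodicity holds. ∎
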